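\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}

\title{\bf Double planes near the Bogomolov--Miyaoka--Yau line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth compact ball quotients that carry a hyperelliptic fibration, and infinitely many double planes with $K^2=9\chi-6$. We also show that every pair of integers with $2\chi-6\le K^2\le 9\chi-324$ is realized by a minimal surface whose canonical map has degree $2$ onto a rational surface.
\end{abstract}

{\footnotesize
\noindent\textbf{Mathematics Subject Classification (2020):} 14J29, 14D06.\\
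\textbf{Key words:} Surfaces of general type, Double planes, Canonical maps, Abelian covers.}

\section{Introduction}

All surfaces are complex and projective, and we write $\chi=\chi(\OO_X)$ and $K^2=K_X^2$. A surface is a \emph{double plane} if it has a rational map of degree $2$ onto $\PP^2$. The geography of double planes is the problem of deciding which of the pairs $(\chi,K^2)$ allowed by the following classical theorem they realize.

\begin{Theorem}[Noether, Miyaoka \cite{Mi}, Yau \cite{Ya}]\label{classical}
A minimal surface of general type satisfies $2\chi-6\le K^2\le 9\chi$. If $K^2=9\chi$, it is a quotient of the complex $2$-ball.
\end{Theorem}

U.~Persson \cite{Pe1,Pe2} studied double covers of ruled surfaces and used them to fill most of the region $K^2\le 8\chi$. G.~Xiao \cite{Xi} found the first hyperelliptic fibrations with $K^2>8\chi$. His branch curves were developed further by Z.~Chen \cite{Ch1} and by U.~Persson, C.~Peters and G.~Xiao \cite{PPX}. These constructions stop at $c_1^2/c_2\approx 2.703$, that is, at $K^2/\chi\approx 8.76$.

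Other methods do reach or approach the line $K^2=9\chi$. We mention the base changes of A.~Sommese \cite{So} and Z.~Chen \cite{Ch2}, the cyclic covers of large degree of X.~Roulleau and G.~Urz\'ua \cite{RU}, and the tower of surfaces with $K^2=9\chi-18$ of C.~Rito and X.~Roulleau \cite{RR}. To our knowledge it has remained open whether the constant $9$ is optimal for double planes, or even for double covers of arbitrary ruled surfaces. We show that it is.

\begin{Theorem}\label{main1}
There are minimal surfaces of general type $X$ with a hyperelliptic fibration $X\to B$ of genus $19$ and the following invariants.
\[
\begin{array}{|c|c|c|c|c|}
\hline
\chi & K^2 & 9\chi-K^2 & g(B) & \text{values of } n\\
\hline
21n & 189n & 0 & 1 & n\ge 1\\
\hline
7n-3 & 63n-33 & 6 & 0 & n=a^2+ab+b^2>1,\ \ a,b\in\ZZ\\
\hline
\end{array}
\]
The surfaces in the first row are ball quotients, and those in the second row are double planes.
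\end{Theorem}

The same construction determines the geography of double planes up to a strip of bounded width.

\begin{Theorem}\label{main2}
Every pair of integers $(\chi,K^2)$ with
\[
2\chi-6\le K^2\le 9\chi-324
\]
is realized by a minimal surface of general type with $q=0$ whose canonical map has degree $2$ onto a rational surface.
\end{Theorem}

F.~Fallucca and R.~Pignatelli \cite{FP}, following M.~Mendes Lopes and R.~Pardini \cite[\S5]{MP}, ask which numbers are limits of $K^2/\chi$ along unbounded sequences of surfaces whose canonical map has a given degree. By Theorems \ref{classical} and \ref{main2}, the answer in degree $2$ is the whole interval $[2,9]$.

\medskip
We now outline the construction. We build one fibration of genus $19$ over $\PP^1$ with only three singular fibers. Its general fiber is a $\ZZ_2^2$-cover of a line, branched over images of torsion points of the Legendre elliptic curve. The choice of torsion points is adapted from R.~Livn\'e's ball quotient \cite{Li}, which is a double cover of the elliptic modular surface of level $12$. The new step is to twist the cover so that the involution in each local monodromy group acts freely. A ball quotient is then obtained after a base change of type $(3,3,3)$, which is elliptic, and such base changes can be approximated by self-maps of $\PP^1$. The use of base change to move in the $(\chi,K^2)$-plane goes back to \cite{So,Ch2}.

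The part $K^2\le 8\chi-16$ of Theorem \ref{main2} needs only standard $\ZZ_2^2$-covers, in the spirit of \cite{Pe2,Lo}. We include it for completeness.

\section{$\ZZ_2^2$-coverings and hyperelliptic fibrations}

We first recall the description of $\ZZ_2^2$-covers from \cite{Ca,Pa}.

\begin{Proposition}\label{bidouble}
Let $Y$ be a smooth rational surface and let $D_1,D_2,D_3$ be smooth effective divisors such that $D=\sum D_i$ has normal crossings. Let $L_1,L_2,L_3$ be nontrivial divisor classes with $2L_i\equiv D-D_i$. Then there is a smooth connected $\ZZ_2^2$-cover $\pi\colon X\to Y$ whose three intermediate double covers are branched on the divisors $D-D_i$. It satisfies
\[
2K_X\equiv\pi^*(2K_Y+D),\qquad
\pi_*\omega_X=\omega_Y\oplus\bigoplus_{i}\omega_Y(L_i).
\]
\end{Proposition}

Let $f\colon X\to B$ be a relatively minimal fibration of genus $g\ge2$, and put $K_f=K_X-f^*K_B$. For a fiber $F$ put $d(F)=e(F)+2g-2$, where $e$ is the topological Euler number. With $e_f=\sum_F d(F)$ and $\chi_f=(K_f^2+e_f)/12$ we have
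\begin{equation}\label{abs}
K_X^2=K_f^2+8(g-1)(g(B)-1),\qquad \chi=\chi_f+(g-1)(g(B)-1).
\end{equation}

The next statement is the formula of M.~Cornalba and J.~Harris \cite[Proposition 4.7]{CH}, rewritten in terms of branch points.

\begin{Proposition}\label{CH}
Let $f$ be semistable and hyperelliptic. After a base change, consider the stable model of the quotient line with its $2g+2$ marked branch points. Then $(8g+4)\chi_f$ and $e_f$ are sums over the nodes of the fibers of this model. A node $xy=w^m$, where $w$ is a parameter on the base, with $r$ marked points on one side, contributes as follows.
\[
\begin{array}{|c|c|c|}
\hline
 & (8g+4)\chi_f & e_f\\
\hline
r\text{ even} & m\,r(2g+2-r)/2 & 2m\\
\hline
r\text{ odd} & m\,(r-1)(2g+1-r)/2 & m/2\\
\hline
\end{array}
\]
\end{Proposition}

We call $m$ the \emph{thickness} of the node.

For arbitrary $f$, let $f'$ be a semistable reduction, obtained by a base change of degree $N$, and put $\kappa(f)=K_{f'}^2/N$. Then
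\begin{equation}\label{tan}
K_f^2=\kappa(f)+\sum_F c(F),
\end{equation}
where $c(F)$ depends only on the germ of $f$ along $F$ and vanishes for semistable fibers \cite{Ta}.

We compute $c(F)$ as follows. Let $F'$ be the relatively minimal germ obtained from $F$ by a cyclic base change of prime degree $p$. Let $\Phi$ be the curve fixed by the deck group, and put $D=F'-\Phi$. By the Hurwitz formula, the relative canonical class of the quotient surface pulls back to $K_{f'}+(p-1)D$. Suppose that the minimal resolution of the quotient is relatively minimal, and let $Z$ be its discrepancy divisor. Then
\begin{equation}\label{local}
c(F)=\frac{c(F')+2(p-1)K\cdot D+(p-1)^2D^2}{p}+Z^2 .
\end{equation}

\section{Construction}

\subsection{A curve of genus 19 and its twists}

Consider the Legendre curve $E\colon y^2=x(x-1)(x-t)$ over $\CC(t)$ and its $2$-torsion point $T=(0,0)$. On the $x$-line $E/\pm1$ take the disjoint sets
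\[
\mathcal A=\{1,t\},\qquad \mathcal B=\{0,\infty\}\cup\{x(P):6P=T\},
\]
which have $2$ and $20$ elements. Translation by $T$ acts by $x\mapsto t/x$ and preserves both sets.

We twist the line by this involution. Put $r=\sqrt t$ and
\[
\xi=r\,\frac{x-ir}{x+ir}.
\]
The function $\xi$ is invariant under $(r,x)\mapsto(-r,t/x)$. Hence $\mathcal A$ and $\mathcal B$ are also defined over $\CC(t)$ as subsets of the $\xi$-line. Let $Q,R\in\CC(t)[\xi]$ be squarefree polynomials defining them. For $\alpha,\beta\in\CC(t)^*$, let $\Gamma_{\alpha,\beta}$ be the smooth projective curve over $\CC(t)$ given by
\[
u^2=\alpha\,Q(\xi),\qquad v^2=\beta\,R(\xi).
\]
It is a $\ZZ_2^2$-cover of a line with $22$ branch points, so it has genus $19$. The involutions
\[
j(u,v)=(-u,-v),\qquad j\iota(u,v)=(-u,v),\qquad \iota(u,v)=(u,-v)
\]
have $0$, $4$ and $40$ fixed points respectively. The quotient by $\iota$ is a conic, so $\iota$ is the hyperelliptic involution.

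Near a point of the base, the fibration defined by $\Gamma_{\alpha,\beta}$ depends only on the parities of the orders of $\alpha$ and $\beta$. We call the four possibilities the \emph{local twists}. After a cyclic base change that gives stable reduction, the generator of the deck group acts on the stable fiber by an automorphism $h$. Changing the local twist composes $h$ with $j$, $j\iota$ or $\iota$.

For $t\ne0,1,\infty$ the $22$ branch points remain distinct, so one local twist has a smooth fiber. The other three give fibers $F_j$, $F_{j\iota}$, $F_\iota$. Each is obtained from a smooth germ by dividing by an involution with $\nu=0,4,40$ isolated fixed points and resolving the nodes. Thus $d=18+3\nu/2$, and (\ref{local}) gives
\begin{equation}\label{twists}
(c,d)(F_j)=(36,18),\quad (c,d)(F_{j\iota})=(36,24),\quad (c,d)(F_\iota)=(36,78).
\end{equation}

\subsection{The fibers over $0$, $1$ and $\infty$}

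Let $\widetilde E\to E$ be the \'etale double cover obtained by adjoining $\sqrt x$. It is the isogeny of degree $2$ that maps $\widetilde E[2]$ onto $\{O,T\}$. Geometrically, the function $y/\sqrt x$ identifies the conic $\Gamma_{\alpha,\beta}/\iota$ with $\widetilde E/\pm1$, and $j$ acts on it as translation by the kernel of the isogeny. The $40$ branch points on the conic are the classes of $\widetilde E[2]$ and of the $72$ points lying over $\{P:6P=T\}$.

Near each of $0,1,\infty$, the curve $E$ is, up to a quadratic twist, a Tate curve $\CC^*/q^{\ZZ}$ with $q=\sigma^2$ for a local parameter $\sigma$. The point $T$ specializes to the node at $t=0,\infty$, and to a smooth point at $t=1$. So we have two cases.
\begin{itemize}
\item At $t=0,\infty$ we may assume $T=\sigma$. Put $\sigma=w^{12}$. Then $\widetilde E=\CC^*/w^{12\ZZ}$ and the isogeny is $z\mapsto z^2$. The $72$ points are $\zeta w^\ell$ with $\zeta^{12}=1$ and $\ell$ odd.
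\item At $t=1$ we have $T=-1$. Put $\sigma=w^3$. Again $\widetilde E=\CC^*/w^{12\ZZ}$, and the isogeny is $z\mapsto z$. The $72$ points are $\zeta w^\ell$ with $\zeta^6=-1$ and $\ell$ arbitrary.
\end{itemize}
In both cases $\widetilde E[2]=\{\pm1,\pm w^6\}$, and every point of $\widetilde E/\pm1$ has a representative with $|w|^6\le|z|\le1$. Put $z_\ell=z/w^\ell$. As $w\to0$, the marked conic degenerates to a chain of lines $P_\ell$. The coordinate on $P_\ell$ is $z_\ell$ for $0<\ell<6$, and $z_\ell+z_\ell^{-1}$ for $\ell=0,6$.
\[
\begin{array}{|c|c|c|c|}
\hline
t & \text{chain} & \text{marked points} & \text{thicknesses in } w\\
\hline
0,\infty & P_0,P_1,P_3,P_5,P_6 & 2,12,12,12,2 & 1,2,2,1\\
\hline
1 & P_0,P_1,\dots,P_6 & 5,6,6,6,6,6,5 & 1,1,1,1,1,1\\
\hline
\end{array}
\]
We apply Proposition \ref{CH}, where $8g+4=156$, and divide by the degree of $w\mapsto\sigma$. The contributions to $(156\chi_f,\,e_f)$ are
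\begin{align*}
\tfrac1{12}\bigl(2(38+364),\,12\bigr)&=(67,1) &&\text{at } t=0,\infty,\\
\tfrac13\bigl(2(68+140+176),\,3\bigr)&=(256,1) &&\text{at } t=1.
\end{align*}
Hence, for all $\alpha$ and $\beta$,
\begin{equation}\label{kappa}
\kappa=12\cdot\frac{67+67+256}{156}-3=27 .
\end{equation}

\begin{Lemma}\label{good}
At each of $t=0,1,\infty$ there is a local twist for which the stable fiber $C$ and its automorphism $h$ have the following properties.
\begin{enumerate}
\item $h^6=1$, and $h^3$ has no fixed points.
\item The stable model exists over the disc $\sigma=s^6$, its total space is smooth, and $C$ has six nodes.
\item The fixed locus of $h^2$ is the disjoint union of two nodes and a smooth curve $\Phi$ without rational components, with $e(\Phi)=-8$.
\item The curve $D=C-\Phi$ satisfies $K\cdot D=24$ and $D\cdot\Phi=4$, and each component of $D/h^2$ has geometric genus $1$.
\end{enumerate}
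At $t=0$ and $t=\infty$ such a twist exists for either parity of the order of $\alpha$.
\end{Lemma}

\begin{proof}
Write $C_\ell$ for the component over $P_\ell$ and $\bar h$ for the map induced by $h$ on the conic. Once we know that $h^6=1$ on $C$, the stable model descends to the $s$-disc.

\emph{The points $t=0,\infty$.} Here $C=C_1\cup C_3\cup C_5$, and each component has geometric genus $5$. The curve $C_3$ meets each of $C_1,C_5$ in two points exchanged by $\iota$. Each of $C_1,C_5$ has one node, obtained by contracting the rational curve over $P_0$ or $P_6$. All six nodes have thickness $2$ in $w$, hence thickness $1$ in $s=w^2$.

Since $\sqrt t$ is branched at these points, $h$ acts on the $x$-line as translation by $T$. So $\bar h$ is translation by one of the points $\pm w^6$ over $T$, the sign depending on $\alpha$. With $\rho=e^{2\pi i/12}$, and using $z\sim w^{12}/z$, we obtain $\bar h(z,w)=(\pm w^6/z,\rho w)$. Therefore
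\[
z_\ell\circ\bar h=\pm\rho^{-\ell}/z_{6-\ell},\qquad z_\ell\circ\bar h^2=\rho^{6-2\ell}z_\ell .
\]
For either sign, $\bar h$ exchanges $P_1$ and $P_5$, and acts on $P_3$ as an involution whose two fixed points satisfy $z_3^{12}=-1$. They are not branch points, because these satisfy $z_3^{12}=1$. Thus $h^2$ fixes their four preimages, and $h^2=1$ on $C_3$.

Replacing $h$ by $\iota h$ if necessary, we may assume that $h$ exchanges the two points over one of the fixed points. Then $h$ has $0$ or $2$ fixed points on $C_3$. For an involution of a curve of genus $5$ this number is divisible by $4$, so it is $0$. Since $h^3$ exchanges the disjoint curves $C_1$ and $C_5$, it acts freely on $C$.

The map $h^6$ covers the identity of $P_1$ and $P_5$ and fixes the points where $C_1$ and $C_5$ meet $C_3$. Hence $h^6=1$. Finally, $h^2$ has order $3$ on $C_1$ and $C_5$. On each normalization it fixes exactly the four points over $0$ and $\infty$, so the quotient has genus $1$. Properties (3) and (4) follow with $\Phi=C_3$ and $K\cdot C_1=K\cdot C_5=12$.

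\emph{The point $t=1$.} Here $C=C_0\cup\dots\cup C_6$ is a chain of smooth curves of genera $2,3,3,3,3,3,2$. Its six nodes have thickness $1$ in $s=w^{1/2}$.

Since $\sqrt t$ is unbranched, $h$ acts trivially on the $x$-line. So one local twist has an automorphism $h_0$ with $\bar h_0(z,w)=(z,\omega w)$, where $\omega=e^{2\pi i/3}$. This multiplies $z_\ell$ by $\omega^{-\ell}$. After composing with $\iota$ if necessary, $h_0=1$ on $C_3$. The map $h_0^3$ acts on each component as $1$ or $\iota$, so $h_0^6=1$.

We take the twist with $h=jh_0$. The involution $j$ commutes with $h_0$, so $h^6=1$. It induces $z\mapsto w^6/z$ on the conic, and so reverses the chain. It fixes no smooth point of $C$, because such a point would deform to a fixed point on the nearby fibers. Hence $h^3$, which reverses the chain and equals $j$ on $C_3$, acts freely.

The map $h^2=h_0^2$ has order $3$ and is the identity on $\Phi=C_0+C_3+C_6$. On each of $C_1,C_2,C_4,C_5$ it fixes only the two nodes, so the quotient has genus $1$. Each of these four curves has $K\cdot C_\ell=6$. This gives (3) and (4), the two isolated fixed points being $C_1\cap C_2$ and $C_4\cap C_5$.
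\end{proof}

We call the twists of Lemma \ref{good} \emph{good}. For a good twist, let $F^{(m)}$ be the fiber of the relatively minimal model after a base change with ramification index $m$.

\begin{Lemma}\label{table}
The fibers $F^{(1)}$ and $F^{(3)}$ are divisible by $2$ as divisors, and
\[
\begin{array}{|c|c|c|c|c|}
\hline
m&1&2&3&4\\
\hline
c(F^{(m)})&49&26&36&24\\
\hline
d(F^{(m)})&30&24&21&28\\
\hline
\end{array}
\]
\end{Lemma}

\begin{proof}
We have $F^{(6)}=C$ and $e(C)=-36+6=-30$. The germ $F^{(3)}$ is the quotient of this germ by the free involution $h^3$. So it is a double fiber with $e=-15$, and (\ref{local}) gives $c=36$.

For $m=2$ we divide by $h^2$. At an isolated fixed point the local equation is $xy=s$. The map $h^2$ multiplies each of $x,y,s$ by a primitive cube root of unity, so it acts on $x$ and $y$ by the same one. The quotient thus has two singular points of type $\frac13(1,1)$. They are resolved by two $(-3)$-curves, whose sum we call $N$. These are the only rational components of the fiber, so the resolution is relatively minimal. Since $D^2=-4$ and the fixed locus has Euler number $-6$, we get
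\[
c(F^{(2)})=\frac{4\cdot24-4\cdot4}{3}-\frac23=26,\qquad
e(F^{(2)})=\frac{-30+2(-6)}{3}+2=-12 .
\]

The involution induced by $h^3$ on this germ is free, because $h$, $h^3$ and $h^5$ have no fixed points. So $F^{(1)}$ is divisible by $2$ and has $e=-6$ and $c=(26+72)/2=49$.

For $m=4$, write $F^{(2)}=\bar\Phi+3\bar D+2N$, where $\bar\Phi$ and $\bar D$ are the strict transforms of the images of $\Phi$ and $D$. The curve $\bar D$ is a disjoint union of smooth elliptic curves, and $\bar D\cdot\bar\Phi=\bar D\cdot N=4$. From $F^{(2)}\cdot\bar D=0$ we get $\bar D^2=-4$ and $K\cdot\bar D=4$. Hence $M=\bar D+N$ has $K\cdot M=6$ and $M^2=-2$.

The normalized quadratic base change is the double cover branched on $\bar\Phi+\bar D$. It has four nodes, and its relative canonical class is the pullback of $K_f-M$. The rational components of the resolved fiber are four $(-2)$-curves and two $(-6)$-curves, so the resolution is relatively minimal. Thus
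\[
c(F^{(4)})=2(26-2\cdot6-2)=24,\qquad e(F^{(4)})=-12+4=-8.\qedhere
\]
\end{proof}

\subsection{Base changes and their invariants}

\begin{Proposition}\label{global}
For suitable $\alpha,\beta$, the relatively minimal model $f_0\colon X_0\to\PP^1$ of $\Gamma_{\alpha,\beta}$ is smooth over $\PP^1\setminus\{0,1,\infty\}$ and has good twists at $0,1,\infty$.
\end{Proposition}

\begin{proof}
The parities of the orders of a rational function on $\PP^1$ can be prescribed at all points but one, provided almost all of them are even. Choose $\alpha$ with the required parity at every point other than $t=0$. By Lemma \ref{good}, its parity at $0$ does not matter. Then choose $\beta$ with the required parity at every point other than an auxiliary point $t_0\ne0,1,\infty$.

The fiber over $t_0$ is now either smooth or of type $F_\iota$. In the second case (\ref{tan}), (\ref{twists}), (\ref{kappa}) and Lemma \ref{table} would give
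\[
12\chi_{f_0}=27+3(49+30)+(36+78)=378,
\]
which is not divisible by $12$. So the fiber is smooth.
\end{proof}

Let $\psi\colon B\to\PP^1$ have degree $n$. Suppose that the preimage of $\{0,1,\infty\}$ consists of $k_m$ points of ramification index $m$ for $m=1,3,4$, so that $k_1+3k_3+4k_4=3n$. Let $f\colon X_\psi\to B$ be the relatively minimal model of the pullback of $f_0$. Then
\begin{equation}\label{bc}
K_f^2=27n+49k_1+36k_3+24k_4,\qquad e_f=30k_1+21k_3+28k_4 .
\end{equation}

\begin{Remark}\label{minimal}
Suppose that a relatively minimal fibration has $g(B)\ge1$, or has $B=\PP^1$ and at least four fibers divisible by $2$. Then it has no horizontal rational curve. Indeed, in the second case the normalization of such a curve, of degree $\delta$ over $B$, would have total ramification at least $4\cdot\delta/2>2\delta-2$. So the surface is minimal, and it is of general type as soon as $K^2>9$.
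\end{Remark}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $A=\CC/\ZZ[\omega]$, and identify $A/\langle\omega\rangle$ with $\PP^1$ so that the branch points are $0,1,\infty$.

For the first row, let $\psi$ be the composition of an isogeny $B\to A$ of degree $n$ with $A\to\PP^1$. It has degree $3n$, with $k_3=3n$ and $k_1=k_4=0$. By (\ref{abs}) and (\ref{bc}), $K^2=189n$ and $\chi=21n$.

For the second row, multiplication by an element of $\ZZ[\omega]$ of norm $n$ descends to a map $\psi_n\colon\PP^1\to\PP^1$ of degree $n$. The points $0,1,\infty$ are unramified and are mapped into $\{0,1,\infty\}$. All other points over this set have index $3$. So $k_1=3$, $k_3=n-1$ and $k_4=0$, which gives $K^2=63n-33$ and $\chi=7n-3$. There are $n+2\ge4$ fibers divisible by $2$. The quotient by $\iota$ is birational to a conic bundle over $\PP^1$, hence rational.

In both cases the surface is minimal and of general type by Remark \ref{minimal}.
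\end{proof}

\subsection{The canonical map}

\begin{Lemma}\label{can}
Let $X\to\PP^1$ be a hyperelliptic fibration of genus $g\ge2$ with general fiber $F$. If $H^0(K_X)\to H^0(K_F)$ is onto and $p_g(X)>g$, then the canonical map of $X$ has degree $2$ onto a rational surface.
\end{Lemma}

\begin{proof}
The ratios of canonical sections are invariant under the hyperelliptic involution. Since $K_X-F$ is effective, the field they generate contains $\CC(\PP^1)$. By surjectivity, it is the function field of the canonical image of the generic fiber. This field has index $2$ in $\CC(X)$ and is rational.
\end{proof}

Let $B=\PP^1$. Choose $2p_1+2p_2$ distinct points over which $X_\psi$ is smooth. Multiplying $\alpha$ and $\beta$ by suitable functions on $B$, we replace $2p_1$ of these fibers by $F_j$ and the other $2p_2$ by $F_{j\iota}$, leaving all other germs unchanged. Call the result $f'\colon X_\psi(p_1,p_2)\to\PP^1$.

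\begin{Lemma}\label{cantwist}
Suppose that $p_1,p_2\ge2$ and that $X=X_\psi(p_1,p_2)$ has $\chi>20$ and $K^2>9$. Then $X$ is minimal of general type, $q(X)=0$, and its canonical map has degree $2$ onto a rational surface.
\end{Lemma}

\begin{proof}
The $2p_1$ fibers $F_j$ are double, so Remark \ref{minimal} applies.

Write $f_*\omega_{X_\psi/\PP^1}=V^+\oplus V^-$ for the eigenbundles of $j$. By Fujita's theorem \cite{Fu}, they are sums of line bundles of nonnegative degree. The involution $\iota$ acts on both by $-1$.

The surface $X$ is birational to $(X_\psi\times_{\PP^1}B')/\ZZ_2^2$, where $B'\to\PP^1$ is the $\ZZ_2^2$-cover with inertia $j$ at $2p_1$ points and $j\iota$ at $2p_2$ points. On $V^-$ the involutions $j$ and $j\iota$ act by $-1$ and $+1$, and on $V^+$ the signs are reversed. Taking invariant forms gives
\[
f'_*\omega_X=V^-(p_1-2)\oplus V^+(p_2-2).
\]
This bundle is globally generated. So $q(X)=h^1(f'_*\omega_X)=0$ and $p_g(X)>19$, and Lemma \ref{can} applies.
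\end{proof}

\subsection{Variations}

We now prove Theorem \ref{main2}. Its hypothesis implies $\chi\ge46$. Put
\[
\Delta=9\chi-K^2,\qquad \tau=K^2-8\chi .
\]
These two numbers determine $\chi$ and $K^2$.

\subsubsection{Variation 1: $K^2\ge 8\chi-15$}

\begin{Lemma}\label{hurwitz}
For all $n\ge2$ and $a,b\ge0$ there is a map $\psi\colon\PP^1\to\PP^1$ of degree $n+a+4b$ with $k_3=n-2+b$ and $k_4=b$, all other points over $\{0,1,\infty\}$ being unramified.
\end{Lemma}

\begin{proof}
By the Riemann existence theorem we may work with monodromy permutations. We use two operations, both of which preserve connectedness and genus $0$.

First, two covers can be joined. Take their disjoint union and add two new branch points, both with the same transposition exchanging a sheet of one cover with a sheet of the other. The degrees and the numbers $k_m$ add. Second, a $3$-cycle over $0$, $1$ or $\infty$ can be split off and placed over a new branch point. This lowers $k_3$ by $1$.

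Every positive integer has the form $x_1^2+3x_2^2+x_3^2+3x_4^2$ (see \cite{Ra}). So $n$ is a sum $n_1+n_2$ of two positive norms from $\ZZ[\omega]$, or is itself a norm. In the first case we join $\psi_{n_1}$ and $\psi_{n_2}$. In the second case we split off one $3$-cycle of $\psi_n$. Either way we obtain a map of degree $n$ with $k_3=n-2$.

Finally we join to it $a$ copies of the identity and $b$ copies of $z\mapsto z^3(z-1)$. The latter map has degree $4$ and $k_3=k_4=1$.
\end{proof}

For $B=\PP^1$, formulas (\ref{abs}) and (\ref{bc}) show that $X_\psi$ has
\[
\Delta=24\deg\psi-24k_3-26k_4-18,\qquad \tau=-2\deg\psi+9k_3+4k_4 .
\]
By (\ref{twists}), two fibers $F_j$ add $(9,0)$ to $(\Delta,\tau)$, and two fibers $F_{j\iota}$ add $(18,-8)$. So for $\psi$ as in Lemma \ref{hurwitz}, the surface $X_\psi(p_1,p_2)$ has
\begin{align}
\Delta&=30+24a+46b+9(p_1+2p_2),\label{D}\\
\tau&=7n-18-2a+5b-8p_2.\label{T}
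\end{align}

Let $\Delta\ge324$ and $\tau\ge-15$ be given. Choose $a,b\in\{0,1,2\}$ such that $\Delta_0=30+24a+46b$ is congruent to $\Delta$ modulo $9$. Since $\Delta_0\le170$, the integer $(\Delta-\Delta_0)/9$ is at least $18$.

Next choose $p_2\in\{2,\dots,8\}$ such that (\ref{T}) has an integer solution $n$. Then $7n\ge-15+18-10+16=9$, so $n\ge2$. Equation (\ref{D}) now gives $p_1\ge18-16=2$. By Lemma \ref{cantwist}, $X_\psi(p_1,p_2)$ is the required surface.

\subsubsection{Variation 2: $K^2\le 8\chi-16$}

For $K^2=2\chi-6$ we take Horikawa's surfaces with $K^2=2p_g-4$. They exist for every $p_g\ge3$, they are regular, and their canonical map has degree $2$ onto a rational surface \cite{Ho}. So assume $K^2\ge2\chi-5$.

Let $F$ and $G$ be the classes of the two rulings of $\PP^1\times\PP^1$. We take branch divisors in the classes $g_iG+a_iF$, with $a_1\equiv a_2\equiv a_3\pmod 2$, all three passing through $\nu$ common points. The numbers are chosen as follows.

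\begin{enumerate}
\item If $K^2\le4\chi-12$, take $(g_1,g_2,g_3)=(1,1,3)$. Write $K^2=2\chi-6+2m-\nu$ with $\nu\in\{0,1\}$, so that $1\le m\le\chi-3$. Put $a_3=\chi+1-m$, take $a_1\in\{0,1\}$ of the same parity, and put $a_2=2m-a_1$.
\item If $K^2\ge4\chi-11$, take $(g_1,g_2,g_3)=(0,2,4)$. Write $K^2=8\chi-4m-\nu$ with $0\le\nu\le3$, so that $4\le m\le\chi+2$. Take $a_3\equiv m\pmod2$, with $a_3\in\{0,1\}$ if $m\le\chi$ and $a_3\in\{3,4\}$ otherwise. Put $a_2=m-2a_3$ and $a_1=2\chi+4-2m+a_3$. Then $a_1,a_2\ge3$.
\end{enumerate}
In both cases
\begin{equation}\label{ineq}
a_2\ge\nu,\qquad a_1+a_3\ge4,\qquad a_2+a_3\ge4,\qquad a_1+a_2+a_3-4\ge\nu .
\end{equation}

Choose smooth transversal curves in $|g_1G+a_1F|$ and $|g_3G+a_3F|$, and $\nu$ of their intersection points lying on distinct members of $|F|$. Let $Y$ be the blow-up at these points, $\mathcal E$ the sum of the exceptional curves, and $D_1,D_3$ the strict transforms.

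The system $|G+\nu F-\mathcal E|$ is base point free. Indeed, it contains $|G|$ plus the strict transforms of the $\nu$ fibers through the points. Moreover, for each point, the member made of the line $G$ through it, a general fiber and the fibers through the other points misses the strict transform of the fiber through that point.

By (\ref{ineq}) and Bertini's theorem, we can choose $D_2\in|g_2G+a_2F-\mathcal E|$ so that Proposition \ref{bidouble} applies. Let $X\to Y$ be the resulting cover. The divisor
\[
2K_Y+D\equiv\Bigl(\sum g_i-4\Bigr)G+\Bigl(\sum a_i-4\Bigr)F-\mathcal E
\]
is nef by (\ref{ineq}). For $\{i,k,l\}=\{1,2,3\}$, the class
\[
K_Y+L_i\equiv\Bigl(\frac{g_k+g_l}{2}-2\Bigr)G+\Bigl(\frac{a_k+a_l}{2}-2\Bigr)F
\]
is pulled back from $\PP^1\times\PP^1$ and has both coefficients at least $-1$. Hence $q(X)=0$, and the other invariants are as follows.
\[
\begin{array}{|c|c|c|}
\hline
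\text{case} & \chi(\OO_X) & K_X^2\\
\hline
1 & (a_1+a_2)/2+a_3-1 & 2(a_1+a_2+a_3-4)-\nu\\
\hline
2 & (a_1+3a_3)/2+a_2-2 & 4(a_1+a_2+a_3-4)-\nu\\
\hline
\end{array}
\]
Substituting the values of the $a_i$ gives the prescribed pair $(\chi,K^2)$. In particular $K_X$ is nef and big.

The pencil $|F|$ induces a fibration of genus $2$ or $3$ on $X$. It is hyperelliptic because $(D_1+D_2)\cdot F=2$. By (\ref{ineq}), the sections of $K_Y+L_1$ and $K_Y+L_2$ restrict onto all the canonical forms of the general fiber. Lemma \ref{can} now completes the proof of Theorem \ref{main2}. \qed

\begin{Remark}
The surfaces of Theorem \ref{main1} and of Variation 1 have infinite fundamental group, since they have an elliptic base or at least four multiple fibers. We do not know whether simply connected double planes approach the line $K^2=9\chi$, nor whether a double plane can lie on it.
\end{Remark}

\end{document}
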